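\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Trel}{T_{\rm rel}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
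\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Polynomial relaxation in the 2D XY model]{Polynomial relaxation time in the 2D XY model at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Langevin dynamics of the XY model on an $L\times L$ box, with free or periodic boundary conditions, has relaxation time at most polynomial in $L$ at every fixed and sufficiently low temperature. The same holds for the mixing time from the worst initial configuration, and for the heat-bath dynamics. This settles, for the planar XY model in this regime, the polynomial relaxation problem raised by Caputo, Ott and Shapira. The proof has two parts. Sparse neutral groups of vortices can be integrated out on all scales without losing convexity. Whatever is left either has energy $O(\log L)$, or can be lowered in energy across a barrier of height $O(\log L)$.
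\end{abstract}

\maketitle

\section{Introduction}

At low temperature the two-dimensional XY model is massless: spin waves make correlations decay as a power of the distance, and vortices are bound in neutral groups \cite{KT,FS}. This phase has been studied in depth at equilibrium, but little is known about the time that a local reversible dynamics needs to reach it. The spectral gap detects every metastable state, however unlikely. To bound it one must therefore control arbitrary arrangements of vortices, which interact at long range through a fluctuating medium.

Relaxation times of $O(N)$ models are well understood at high temperature \cite{BB19,LL} and on the complete graph \cite{BM}. Caputo, Ott and Shapira \cite{COS}, following \cite{CS}, studied the one-dimensional chain as $\beta\to\infty$ and found an exponential slowdown exactly when the chain can wind. They conjectured that for $N\ge2$ and $d\ge 2$ the relaxation time in a box of side $L$ is $O(L^d)$ at any fixed temperature. They also singled out the weaker statement, that it is bounded by some power of $L$, as a hard open problem.

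In the plane, correlations are now known to decay exponentially at all temperatures when $N\geq3$; see \cite{DHY} and the independent proof by OpenAI discussed there. So $N=2$ is the planar case with a massless phase. In that phase we know of no published bound better than the general one of surface order, $e^{C(\beta)L}$, cf.\ \cite{Mar}. The closest results are the sharp gap estimates of \cite{BB20} for hierarchical sine-Gordon and Discrete Gaussian models. For the planar Ising model, polynomial bounds were proved at criticality in \cite{LS} and with plus boundary conditions in \cite{GG}, but the XY dynamics lacks the monotonicity of the Ising dynamics. Here we prove a polynomial bound for the XY model at low temperature.

\subsection{Model and results}

Let $\Lambda$ be the box $\{1,\dots,L\}^2$ (free boundary conditions) or the torus $(\Z/L\Z)^2$ (periodic boundary conditions), with $L\ge3$. Let $E$ be its set of nearest neighbor edges, each with a fixed orientation. Spins are angles $\theta\in(\R/2\pi\Z)^\Lambda$, and the Gibbs measure is
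\[
\mu(d\theta)\propto e^{-\beta H(\theta)}d\theta,\qquad H(\theta)=\sum_{e\in E}V(\nabla_e\theta),\qquad V(x)=1-\cos x .
\]
With $D_x=\partial/\partial\theta_x$, the Langevin dynamics has generator $\sum_x(\beta^{-1}D_x^2-(D_xH)D_x)$. Its relaxation time, the inverse of the spectral gap, is
\[
\Trel(L,\beta)=\sup_f\frac{\Var_\mu(f)}{\beta^{-1}\mu(|Df|^2)},
\]
where $f$ ranges over non-constant smooth functions.

\begin{theorem}[XY model in two dimensions]\label{th:main}
There are absolute constants $\beta_0$ and $C$ such that, for every $\beta\ge\beta_0$ and every $L$, with free or periodic boundary conditions,
\[
\Trel(L,\beta)\le C(\beta)\,L^{C\beta},
\]
where $C(\beta)$ depends only on $\beta$.
\end{theorem}

Some power of $L$ is necessary. Indeed, the test function $\sum_x\cos\theta_x$ gives $\Trel\ge\beta L^{-2}\sum_{x,y}\mu(\cos(\theta_x-\theta_y))$, which grows polynomially at low temperature \cite{FS}.

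The theorem also controls convergence from arbitrary initial conditions. It extends to the heat-bath dynamics, which resamples each spin from its conditional law at rate one.

\begin{corollary}[Mixing time]\label{cor:mix}
Let $\beta\ge\beta_0$, with free or periodic boundary conditions. For both the Langevin and the heat-bath dynamics, the relaxation time and the worst-case total variation mixing time are at most $C(\beta)L^{C\beta}$.
\end{corollary}

\subsection{Discussion and open problems}

We first describe the proof. We write the XY weight as a mixture of nearly Gaussian weights, so that the model is convex once its \emph{defects}, vortices and dipoles, are given. We then take two independent copies. The variance of $f$ measures how $f$ changes when the copies are exchanged, and we perform the exchange one group of defects at a time. To this end the defects are sorted into isolated neutral clusters on all scales, plus a remainder.

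The clusters can be integrated out while keeping the Hamiltonian uniformly convex. This gives a polynomial Poincar\'e inequality for their exchange (Section \ref{sec:fiber}). A remainder of energy at most $\log L$ is treated as one more cluster. The main difficulty is a heavy remainder, which may contain of order $L^2$ vortices. We show that it is always unstable: a part of it, of size $O(\log L)$, can be removed with a definite gain in energy (Section \ref{sec:heavy}). This rests on a deterministic statement, Lemma \ref{lem:dec}, which splits the Coulomb field of the remainder into small, nearly orthogonal pieces with integer vorticity. No estimate on the probability of defects is needed.

Several ingredients come from earlier work. The sorting of defects is modeled on that of Fr\"ohlich and Spencer \cite{FS}. Mixture representations of non-convex potentials appear in \cite{BK,BCS}. Convexity is recovered by partial integration in \cite{CDM}, and is used scale by scale to bound a spectral gap in \cite{BB20}; our two-scale step is of the type in \cite{OR}. Exchanging two copies piece by piece is the idea behind canonical paths \cite{Sin}, and was used recently for weak Poincar\'e inequalities in \cite{GS}. The comparison of opposite shifts is Pfister's \cite{Pfi}. Counting energy on disjoint annuli is familiar from Ginzburg--Landau theory \cite{Jer,San}.

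We do not obtain the exponent $2$ conjectured in \cite{COS}. On the torus an exponent proportional to $\beta$ should be expected, because a change of winding number requires a vortex pair at distance of order $L$. This obstruction is absent for free boundary conditions, where our bound is presumably far from sharp. Our proof does not cover temperatures up to the Kosterlitz--Thouless point, arbitrary fixed boundary spins, or dimensions $d\ge3$.

\subsection*{Conventions}
The constants $C,c>0$ are absolute unless a dependence is shown. We take $\beta$ large and $L\ge L_0(\beta)$; smaller $L$ are absorbed in $C(\beta)$ by comparison with the uniform measure. We write $o(1)$ for a quantity that tends to $0$ as $\beta\to\infty$, uniformly in $L\ge L_0(\beta)$ and in the configuration.

\section{Coordinates and defects}

\subsection{Fields}

A \emph{field} is an element $h\in\R^E$. Its $\ell^2$ norm is $\|h\|$, or $\|h\|_A$ when restricted to the edges of a region $A$. Distances are Euclidean, and $B(x,r)$ is the part of $\Lambda$ within distance $r$ of $x$. A \emph{face} is a unit plaquette; the dual graph of the box has one more vertex, the outer face. We write $dh(x)$ for the circulation of $h$ around the face $x$. Equivalently, $h$ is a flow on the dual graph with divergence $dh$. The unit flow along a dual path $\gamma$ is $\one_\gamma$.

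Let $\cG$ be the space of gradients and $\Pi$ the orthogonal projection onto $\cG^\perp$. In the box, $\Pi h$ is determined by $dh$. On the torus it is determined by $dh$ and by the circulations of $h$ along two fixed non-contractible cycles, which we call its periods. We use four standard facts of discrete potential theory, see e.g.\ \cite{LaLi}.

\begin{itemize}
\item[(P1)] If $\varphi$ is harmonic in $B(x,r)$ and $1\le s\le r\le L/4$, then $\|\nabla\varphi\|_{B(x,s)}\le C(s/r)\|\nabla\varphi\|_{B(x,r)}$.
\item[(P2)] If $\gamma$ is a shortest dual path between two faces at distance $r$, then $\|2\pi\Pi\one_\gamma\|^2\le4\pi\log r+C$. If $\gamma$ joins the outer face to a face at distance $r$ from it, then $\|2\pi\Pi\one_\gamma\|^2\le2\pi\log r+C$.
\item[(P3)] Let $A$ be an annulus with radii $1\le r<R\le L/4$. Suppose that $dh=0$ in $A$ and $h$ has circulation $\pm\phi$ around $A$, or that $|h|\ge\sum_\gamma\phi_\gamma|\one_\gamma|$ for dual paths crossing $A$ with weights $\phi_\gamma\geq0$ of sum $\phi$. Then
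\[
\phi\log(R/r)\le\big(2\pi\log(R/r)+C\big)^{1/2}\|h\|_A .
\]
\item[(P4)] Let $h=\nabla\varphi$ on an annulus with radii $r$ and $2r$, or on such a half or quarter annulus centered on a side or corner of the box. Then $h$ can be cut off to zero on either side of the annulus without creating curl, and its norm on the annulus grows by at most a factor $C$.
\end{itemize}
Here (P2) is the usual estimate of effective resistances. For (P3), test against the dual gradient of $\log|z-x|$. For (P4), multiply $\varphi$ minus its mean by a cutoff function. In the box, (P1) follows by reflection.

For a set $Z$ of faces, let $N_k(Z)$ be the number of dyadic squares of side $2^k$ that meet $Z$, and put
\[
\ent(Z)=\sum_{0\le k\le\lceil\log_2L\rceil}N_k(Z).
\]
This is the size of the dyadic tree spanned by $Z$. Hence at most $e^{Ct}$ sets have $\ent(Z)\le t$.

\subsection{Coordinates}

Fix $\eps=10^{-3}$ and $\kappa=1+\eps$. The symbol $\equiv$ denotes equality modulo $2\pi$.

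\begin{lemma}\label{lem:W}
There are absolute constants $\delta,c_0>0$ with the following property. Let $I=\{0\}\cup\{\delta<|a|<\pi\}$, and let $\varrho$ be Lebesgue measure on $I$ plus a unit mass at $0$. There are smooth functions $W_a:\R\to\R$, $a\in I$, such that
\begin{equation}\label{eq:mix}
e^{-\beta V(x)}=\int_I\ \sum_{\eta\equiv x-a}e^{-\beta W_a(\eta)}\,\varrho(da),
\end{equation}
the integrand is at most $\beta e^{-\beta V(x)}$, and
\begin{gather}
|W_a''-1|\le2\eps,\qquad|W_a'-W_b'|\le1,\qquad W_{-a}(-\eta)=W_a(\eta)\qquad(a,b\in I),\label{eq:W1}\\
|W_a'(\eta)-\kappa\eta|\le C/\beta,\qquad W_a(\eta)-W_0(\eta)\ge c_0-\eps\eta^2\qquad(a\neq0).\label{eq:W2}
\end{gather}
\end{lemma}

\begin{proof}
Let $U(a)=\max_x[V(x)-\frac\kappa2(x-a)^2]$. The maximizer is determined by $a=a(x):=x-\kappa^{-1}\sin x$. So $U$ is smooth, even and periodic, with $U\ge V$, $U(0)=0$ and
\[
U''(a(x))=\frac{\kappa\cos x}{\kappa-\cos x}.
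\]
The function $k(x,a)=\frac\kappa2(x-a)^2+U(a)-V(x)$ is uniformly convex in $a$, with minimum $0$ at $a(x)$. Put $M(x)=\sqrt\beta\int_\R e^{-\beta k(x,a)}da$, an even periodic function. Substituting $a=a(x)+u/\sqrt\beta$ gives
\[
\beta k=u^2\int_0^1(1-t)\,(\kappa+U'')\big(a(x)+tu/\sqrt\beta\big)\,dt ,
\]
which shows that $\|\log M\|_{C^2}\le C$. Choose $\delta<1/2$ such that $U''\ge1/\eps$ on $[-\delta,\delta]$, and set
\[
e^{-\beta W_0(\eta)}=\frac{\sqrt\beta}{M(\eta)}\int_{-\delta}^\delta e^{-\beta[\frac\kappa2(\eta-b)^2+U(b)]}db,\qquad
e^{-\beta W_a(\eta)}=\frac{\sqrt\beta\,e^{-\beta[\frac\kappa2\eta^2+U(a)]}}{M(\eta+a)}\quad(a\ne0).
\]
Then \eqref{eq:mix} is the definition of $M$, and the integrand is at most $C\sqrt\beta e^{-\beta V(x)}$.

Up to errors $O(1/\beta)$, we have $W_0'=\kappa(\eta-\langle b\rangle)$ and $W_0''=\kappa-\beta\kappa^2\Var(b)$, where $b$ has the law given by the integral defining $W_0$. The Brascamp--Lieb inequality \cite{BL} gives $\beta\Var(b)\le\eps$. This proves \eqref{eq:W1}. Finally, $W_0(\eta)\le(\frac12+\eps)\eta^2+o(1)$, while $W_a(\eta)\ge\frac12\eta^2+V(\delta)-o(1)$ for $a\ne0$. So \eqref{eq:W2} holds with $c_0=V(\delta)/2$.
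\end{proof}

From now on we work with two independent copies of the model. Angles and fields have two components, and sums over edges run over both. Applying \eqref{eq:mix} on every edge extends $\mu\otimes\mu$ to a probability measure $\mathbb P$ on triples
\[
\omega=(\theta,\eta,a),\qquad \nabla\theta\equiv\eta+a,
\]
with density proportional to $e^{-\beta\cW}$, where $\cW=\sum_eW_{a_e}(\eta_e)$. The pair $(\eta,a)$ determines $\theta$ up to a global rotation of each copy. Given $a$, the field $\eta$ ranges over countably many translates of $\cG$, each carrying Lebesgue measure. On each translate $\cW$ is uniformly convex.

\subsection{Clusters}\label{sec:clusters}

A face is a \emph{defect} if, in either copy, $d\eta\ne0$ there or one of its edges has $a_e\ne0$. Let $X_0$ be the set of defects. Let $\nu\in(0,1)$ be the absolute constant, depending only on (P1), that appears in the proof of Lemma \ref{lem:convex}. Define
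\[
r_1=\beta^{4/\nu},\qquad r_{j+1}=r_j^{3/2},\qquad s_j=r_j^{5/4},\qquad\tau_j=\min\big\{\log^2r_j,\sqrt{\log r_j\log L}\big\},
\]
and let $J$ be the largest index with $r_{J+1}\le L$. Then
\begin{equation}\label{eq:tau}
\sum_{j\le J}\tau_j\le C\log L,\qquad\sum_{j\le J}\frac{\log r_j}{\tau_j}\le C .
\end{equation}

\begin{definition}
For $j=1,\dots,J$, a \emph{candidate} of level $j$ is a non-empty set $Y\subset X_{j-1}$ of diameter at most $r_j$, at distance more than $r_{j+1}/4$ from $X_{j-1}\setminus Y$. It is a \emph{cluster} if some field $h$ supported within distance $s_j$ of $Y$ satisfies
\[
dh=\one_Y\,d\eta,\qquad\|h\|^2+|Y|\le\tau_j .
\]
In that case $h_Y$ is the field of least norm with these properties, and $a_Y$ is the restriction of $a$ to the edges of the faces of $Y$. Removing all clusters of level $j$ from $X_{j-1}$ gives $X_j$. The \emph{remainder} is $X_*=X_J$, with
\[
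h_*=\Pi\Big(\eta-\sum_Yh_Y\Big),\qquad a_*=a-\sum_Ya_Y,\qquad S_*=\operatorname{supp}a_* .
\]
We put $\cE_Y=\|h_Y\|^2+|Y|$ and $\cE_*=\|h_*\|^2+|X_*|$. The remainder is \emph{light} if $\cE_*\le\log L$, and \emph{heavy} otherwise.
\end{definition}

The field $h_Y+a_Y$ has curl in $2\pi\Z$ and is supported in a disc, so it is a gradient modulo $2\pi$. The same is then true of $h_*+a_*$. A face of $X_*$ with no edge in $S_*$ has $|dh_*|\ge2\pi$, and therefore
\begin{equation}\label{eq:Estar}
\cE_*\le C\big(\|h_*\|^2+|S_*|\big).
\end{equation}

\begin{lemma}\label{lem:ent}
If $Y$ is a cluster or the remainder, then $\ent(Y)\le C(\cE_Y\log\beta+\log L)$.
\end{lemma}

\begin{proof}
Let $j$ be the level of $Y$, with $j=J+1$ for the remainder. Let $n_i$ be the largest size of a subset of $Y$ whose points are more than $r_i$ apart. Fix $i<j$ and a set realizing $n_{i+1}$. For each of its points $x$, let $Y_x=Y\cap B(x,r_{i+1}/3)$. Either $Y_x$ contains two points more than $r_i$ apart, or it is a candidate of level $i$ that was rejected. If $m_i$ is the number of rejected ones, then
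\begin{equation}\label{eq:rec}
n_{i+1}\le n_i/2+m_i .
\end{equation}

Consider a rejected $Y_x$. Suppose that $x$ is farther than $s_i/100$ from the boundary, if there is one, and that $h_Y$ has non-zero circulation around $Y_x$. The circulation is a multiple of $2\pi$. By (P3), the annulus $2r_i\le|z-x|\le s_i/100$ contributes at least $c\log r_i$ to $\|h_Y\|^2$. These annuli are disjoint as $x$ and $i$ vary.

In all other cases $h_Y$ is a gradient on an annulus, half annulus or quarter annulus inside $B(x,s_i)$ that surrounds $Y_x$. We cut it off there using (P4). Since $Y_x$ was rejected, $C\|h_Y\|^2_{B(x,s_i)}+|Y_x|>\tau_i$. For each $i$ this can happen at most $C\cE_Y/\tau_i$ times.

By \eqref{eq:tau} we get $\sum_{i<j}m_i\log r_i\le C\cE_Y$. Since $\log r_{i+1}=\frac32\log r_i$ and $n_1\le|Y|$, the recursion \eqref{eq:rec} gives $\sum_{i\le j}n_i\log r_i\le C\cE_Y\log\beta$. Now $N_k(Y)\le|Y|$ always, and $N_k(Y)\le Cn_i$ when $2^k\ge r_i$. This handles the scales below $r_j$. For larger scales, use $n_j=1$ if $Y$ is a cluster, and $\log L\le\frac32\log r_j$ if it is the remainder.
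\end{proof}

Let $\Gamma$ be the group of order four generated by the exchange of the two copies and by the change of sign of both. Given an element $\sigma_Y\in\Gamma$ for each cluster, an element $\sigma_*\in\Gamma$, and $g\in\cG$, form the configuration
\begin{equation}\label{eq:fiber}
\eta=g+\sigma_*h_*+\sum_Y\sigma_Yh_Y,\qquad a=\sigma_*a_*+\sum_Y\sigma_Ya_Y .
\end{equation}
It has the same defects and the same clusters as $\omega$, with data $\sigma_Yh_Y$ and $\sigma_*h_*$. Indeed, each candidate lies within one cluster or within the remainder, and the test applied to it is $\Gamma$-invariant.

The \emph{fiber} of $\omega$ is the set of configurations \eqref{eq:fiber}, where $\sigma_*$ is free if the remainder is light and is the identity if it is heavy. The fibers partition the configuration space, and we write $\cF$ for the corresponding $\sigma$-field. Since $\varrho\otimes\varrho$ is $\Gamma$-invariant, the conditional law given $\cF$ is obtained by sampling $(g,\sigma)$ with density proportional to $e^{-\beta\cW}$.

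\section{Moving vortices}\label{sec:paths}

This section compares the Langevin dynamics with non-local jumps of energy $O(\log L)$.

\begin{definition}
A \emph{$K$-shift} $T$ is specified by a set $S$ of at most $K\log L$ edges and, for each $b$ in a measurable subset of $I^S$, by $b'\in I^S$, a field $h$ and angles $\alpha$, depending measurably on $b$, such that
\[
\|h\|^2\le K\log L,\qquad h+b'-b\equiv\nabla\alpha .
\]
It acts on configurations with $a|_S=b$ by adding $\alpha$ to $\theta$, adding $h$ to $\eta$, and replacing $b$ by $b'$. We set
\[
\Delta_TF=(F\circ T-F)^2\,\big(1\wedge e^{-\beta(\cW\circ T-\cW)}\big)
\]
on the domain of $T$, and $\Delta_TF=0$ elsewhere.
\end{definition}

\begin{proposition}\label{prop:shift}
For every $K$ there is $A_0$ such that, for all $A\ge A_0$, all $K$-shifts $T$ and all smooth $F=F(\theta)$,
\[
\E[\Delta_TF]\le\cR_A(F):=L^{4A\beta}\,\E|DF|^2+L^{-A\beta}\,\E F^2 .
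\]
\end{proposition}

We will use this only with an absolute constant $K$, on which the constants in this section may depend. We start by constructing the path.

\begin{lemma}\label{lem:path}
If $H(\alpha)\le C\log L$, then $\alpha$ is joined to $0$ by a path of Euclidean length at most $L^5$ on which $H\le C'\log L$.
\end{lemma}

\begin{proof}
We treat one copy at a time. Choose $h\equiv\nabla\alpha$ with $\|h\|^2\le CH(\alpha)$. Adding $tg$ to $h$, with $g\in\cG$ and $0\le t\le1$, gives a path of angles of length at most $CL\|g\|$ on which $H\le(\|h\|+\|g\|)^2$. In this way we first replace $h$ by $\Pi h$. In the same way we can make an elementary step $h\to h\pm2\pi\Pi\one_e$, because $2\pi\Pi\one_e$ is congruent to a gradient of norm at most $2\pi$. It remains to bring $h$ to $0$ by $O(L^3\log L)$ elementary steps with $\|h\|^2=O(\log L)$ throughout. A global rotation then ends the path.

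Let $q=dh/2\pi$, an integer function. Solve $-\Delta u=q$ on the dual graph, with $u=0$ on the outer face in the case of the box. Then $\|h\|^2=4\pi^2\langle q,u\rangle+\|h_0\|^2$, where $h_0$ is the constant part of $h$ on the torus and $h_0=0$ in the box. If $q(x)\ge1$, then some neighbor $y$ has $u(x)-u(y)\ge1/4$. The step that moves a unit charge from $x$ to $y$ changes $\langle q,u\rangle$ by
\[
R_{xy}-2(u(x)-u(y))\le R_{xy}-\tfrac12 ,
\]
where $R_{xy}$ is the effective resistance. On the torus $R_{xy}=\frac12-\frac1{2L^2}$, by symmetry and Foster's theorem. The dual of the box is obtained from the torus by contracting a row and a column, so there $R_{xy}$ is no larger. Negative charges are handled in the same way. Hence $O(L^2\log L)$ steps, each decreasing $\langle q,u\rangle$, lead to $q=0$.

On the torus each step changes $h_0$ by $O(1/L)$. By making $L$ steps along a straight dual cycle we can add a constant field of norm $2\pi$, in either coordinate direction and with either sign. By (P2), the partial sums have squared norm $O(\log L)$. We use these operations to keep $h_0$ bounded, and to remove it at the end.
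\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shift}]
Let $p$ be the density of $\mu\otimes\mu$. Fix $b$, and integrate out $\eta$ and $a|_{S^c}$. By the bound on the integrand in \eqref{eq:mix},
\begin{equation}\label{eq:metro}
\E[\Delta_TF]\le(8\beta)^{|S|}\sup_\alpha\int\big(F(\theta+\alpha)-F(\theta)\big)^2\,\big(p(\theta)\wedge p(\theta+\alpha)\big)\,d\theta ,
\end{equation}
where the supremum is over $\alpha$ with $H(\alpha)\le C\log L$. Fix such an $\alpha$. On the path of Lemma \ref{lem:path} choose points $0=\alpha_0,\dots,\alpha_n=\alpha$, with $n\le L^8$, such that $H(\theta\pm\cdot)$ varies by at most $1$ between consecutive points, for every $\theta$. Write $H_s^\pm(\theta)=H(\theta\pm\alpha_s)-H(\theta)$. Integrating $DF$ along the path and translating $\theta$ gives, for either sign,
\begin{equation}\label{eq:along}
\E\Big[\big(F(\theta\pm\alpha_s)-F(\theta)\big)^2;\ \max_{t\le s}H_t^\pm\le3A\log L\Big]\le L^{(3A+C)\beta}\,\E|DF|^2 .
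\end{equation}

Call $\theta$ \emph{blocked} if $H_s^+>3A\log L$ for some $s$. Since $V(x+y)+V(x-y)-2V(x)\le2V(y)$,
\[
H_s^++H_s^-\le2H(\alpha_s)\le C\log L .
\]
For a blocked $\theta$, take the first $s$ at which one of $H_s^\pm$ exceeds $3A\log L$. The other one is then at most $-(3A-C)\log L$, and \eqref{eq:along} applies to its sign. Comparing $F(\theta)$ with the value at that point, and summing over $s$ and the sign, we get
\begin{equation}\label{eq:blocked}
\E[F^2;\text{blocked}]\le L^{(3A+C)\beta}\,\E|DF|^2+L^{-(3A-C)\beta}\,\E F^2 .
\end{equation}
The same estimates hold for the reversed path $\alpha_{n-s}-\alpha$, whose energy is also $O(\log L)$.

In \eqref{eq:metro}, we use \eqref{eq:along} if $\theta$ is not blocked, or if $\theta+\alpha$ is not blocked for the reversed path. If both are blocked we use \eqref{eq:blocked} twice. For large $A$ this proves the claim.
\end{proof}

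\section{Poincar\'e inequality on a fiber}\label{sec:fiber}

In this section and the next, $F$ is a smooth function of $\theta$ that is invariant under global rotations of each copy, and $A\ge A_0$. The constants $C$ do not depend on $A$.

\begin{proposition}\label{prop:fiber}
We have $\E\Var(F\,|\,\cF)\le L^{C\beta}\cR_A(F)$.
\end{proposition}

We will use the following known fact repeatedly, see \cite{KMP}. It is proved by driving the two Langevin diffusions with the same noise.

\begin{lemma}\label{lem:couple}
Let $\cK,\cK'$ be smooth functions on a Euclidean space such that $\Hess\cK\ge\frac12$ and $\cK'-\cK$ is $\lambda$-Lipschitz. Then the probability measures proportional to $e^{-\beta\cK}$ and $e^{-\beta\cK'}$ can be coupled at distance at most $2\lambda$ almost surely.
\end{lemma}

\subsection{Integrating out the clusters}

Fix a fiber, and a point $x_Y$ in each cluster. We define, level by level, a vertex set $D_Y$ and the set $E_Y$ of edges touching it, called the \emph{cell} of $Y$. If $Y$ has level $j$, start from $B(x_Y,r_{j+1}/20)$. Add $D_{Y'}$ for each cell $E_{Y'}$ that is maximal among those of level less than $j$ and contains an edge touching this ball. These clusters $Y'$ are the \emph{children} of $Y$.

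By induction, $E_Y\subset B(x_Y,r_{j+1}/10)$, and any two cells are nested or disjoint. On $E_Y$, the terms of $\eta$ in \eqref{eq:fiber} that do not come from $Y$ or its descendants add up to the restriction $\zeta$ of a gradient, and the corresponding terms of $a$ vanish. So the energy of the cell is a function $\cW_Y(\zeta,\sigma)$ of $\zeta$ and of the variables $\sigma$ of $Y$ and its descendants.

Let $\cG_Y$ be the space of gradients of functions supported in $D_Y$, and $P_Y$ the orthogonal projection onto it. On the space of restrictions of gradients to $E_Y$, define
\[
e^{-\beta\Psi_Y(\zeta)}=\sum_\sigma\int_{\cG_Y}e^{-\beta\cW_Y(\zeta+g,\sigma)}dg,\qquad\Phi_Y(\zeta)=\Psi_Y(\zeta)+\tfrac12\|P_Y\zeta\|^2 .
\]
Replacing the energy of the cell by $\Phi_Y$ leaves the law of the variables outside unchanged, and fills the cell with a Gaussian field. By \eqref{eq:W1}, and because $\Gamma$ contains the change of sign, $\Phi_Y$ is even.

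\begin{lemma}\label{lem:convex}
For every cluster $Y$, we have $\|\Hess\Phi_Y-\mathrm{Id}\|\le3\eps$.
\end{lemma}

\begin{proof}
Let $Y$ have level $j$. Suppose that the bound holds at lower levels with a constant $\eps_{j-1}\in[2\eps,3\eps]$, where $\eps_0=2\eps$. For $\sigma\in\Gamma$ put
\begin{equation}\label{eq:K}
\cK_\sigma(\zeta)=\sum_{e\in E_Y\setminus\bigcup E_{Y'}}W_{(\sigma a_Y)_e}\big((\zeta+\sigma h_Y)_e\big)+\sum_{Y'}\Phi_{Y'}(\zeta+\sigma h_Y),
\end{equation}
where $Y'$ runs over the children. Up to a constant factor,
\[
e^{-\beta\Psi_Y}=\sum_{\sigma\in\Gamma}e^{-\beta\Psi_\sigma},\qquad e^{-\beta\Psi_\sigma(\zeta)}=\int_{\cG_Y}e^{-\beta\cK_\sigma(\zeta+g)}dg .
\]
The Hessian of $\cK_\sigma$ is within $\eps_{j-1}$ of the identity. So is that of $\Psi_\sigma$ on the orthogonal complement of $\cG_Y$: the lower bound is Pr\'ekopa's theorem (see \cite{BL}), and the upper bound follows by differentiating under the integral. Next,
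\begin{equation}\label{eq:hess}
\Hess\Psi_Y=\langle\Hess\Psi_\sigma\rangle-\beta\Cov(\operatorname{grad}\Psi_\sigma),
\end{equation}
where $\sigma$ has weights proportional to $e^{-\beta\Psi_\sigma}$. We must therefore show that $\Psi_{\sigma'}-\Psi_\sigma$ has a small Lipschitz constant.

Let $\xi$ and $\xi'$ have density proportional to $e^{-\beta\cK_\sigma}$ on $\zeta+\cG_Y$ and on $\zeta'+\cG_Y$. We claim that they can be coupled so that, almost surely,
\begin{equation}\label{eq:decay}
\|\xi-\xi'\|_{B(x_Y,3s_j)}\le Cr_j^{-\nu/4}\|\zeta-\zeta'\| .
\end{equation}
Lemma \ref{lem:couple} gives a coupling with $\|\xi-\xi'\|\le C\|\zeta-\zeta'\|$. Suppose that we have one with $\|\xi-\xi'\|_{B(x_Y,2\rho)}\le m$, where $s_j\le\rho\le r_{j+1}/40$. Let $\cG_\rho\subset\cG_Y$ consist of the gradients of functions supported in $B(x_Y,\rho)$. Let $v$ be the component of $\xi'-\xi$ orthogonal to $\cG_\rho$. Then $\|v\|_{B(x_Y,2\rho)}\le m$, and $v$ is the gradient of a function harmonic in $B(x_Y,\rho)$.

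The cells of children that meet $B(x_Y,\rho+1)$ lie in $B(x_Y,2\rho)$. Since $v\perp\cG_\rho$, the function $g\mapsto\cK_\sigma(\xi+v+g)-\cK_\sigma(\xi+g)$ is $3\eps m$-Lipschitz on $\cG_\rho$. Resample $\xi$ and $\xi'$ along $\cG_\rho$ from their conditional laws, coupled by Lemma \ref{lem:couple}. The marginals are preserved, and the new difference is within $6\eps m$ of $v$. By (P1), there is an absolute constant $M_0>2$ such that its norm on $B(x_Y,2\rho/M_0)$ is at most $m/4+6\eps m\le m/2$. Iterating gives \eqref{eq:decay} with $\nu=\log2/\log M_0$.

By \eqref{eq:W1} and the Hessian bounds, $\cK_{\sigma'}-\cK_\sigma$ is $C\sqrt{\cE_Y}$-Lipschitz for the norm on $B(x_Y,3s_j)$. Moreover, $e^{-\beta(\Psi_{\sigma'}-\Psi_\sigma)(\zeta)}$ is the expectation of $e^{-\beta(\cK_{\sigma'}-\cK_\sigma)(\xi)}$. So \eqref{eq:decay} shows that $\Psi_{\sigma'}-\Psi_\sigma$ is $C\sqrt{\tau_j}\,r_j^{-\nu/4}$-Lipschitz. By \eqref{eq:hess} we may take
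\[
\eps_j=\eps_{j-1}+C\beta\tau_jr_j^{-\nu/2}\le\eps_{j-1}+Cr_j^{-\nu/4}\log^2r_j .
\]
The increments sum to $o(1)$, which closes the induction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fiber}}

Let $\E_Y$ and $\Var_Y$ refer to the law in the fiber when everything is fixed except $P_Yg$ and the variables $\sigma$ of $Y$ and its descendants. Let $\partial F$ be the gradient of $F$ with respect to $g\in\cG$. The Poincar\'e inequality of $\Lambda$ gives $\|\partial F\|\le CL|DF|$.

\subsubsection*{Step 1: Keeping $\sigma_Y$ fixed}
We show that
\begin{equation}\label{eq:step1}
\E_Y\Var_Y(F\,|\,\sigma_Y)\le\frac4\beta\,\E_Y\|\partial F\|^2+9\sum_{Y'}\E_Y\Var_{Y'}F .
\end{equation}
Let $\E'$ be the product of the $\E_{Y'}$ over the children, with variance $\Var'$ and covariance $\Cov'$, and let $\bar F=\E'F$. The children are independent under $\E'$, so $\Var'F\le\sum_{Y'}\E'\Var_{Y'}F$. Given $\sigma_Y$, the law of $\bar F$ can be computed with the Hamiltonian \eqref{eq:K}. By Brascamp--Lieb, its variance is at most $2/\beta$ times the mean square of its gradient along $\cG_Y$. For $v\in\cG_Y$,
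\[
\partial_v\bar F=\E'\partial_vF-\beta\Cov'\Big(F,\sum_{Y'}\partial_v\cW_{Y'}\Big).
\]
Since $\Psi_{Y'}$ is convex, $\beta\Var_{Y'}(\partial_v\cW_{Y'})\le\E_{Y'}\partial_v^2\cW_{Y'}\le2\|v\|^2_{E_{Y'}}$. The squared gradient of $\bar F$ is thus at most $2\E'\|\partial F\|^2+4\beta\Var'F$, and \eqref{eq:step1} follows.

\subsubsection*{Step 2: Changing $\sigma_Y$}
For $\iota\in\Gamma$, let $T_{Y,\iota}$ replace $\sigma_Y$ by $\iota\sigma_Y$ in \eqref{eq:fiber}, keeping $g$ and the other variables $\sigma$ fixed. We show that
\begin{equation}\label{eq:step2}
\Var_YF\le Ce^{C\beta\cE_Y}\Big(\E_Y\Var_Y(F\,|\,\sigma_Y)+\sum_\iota\E_Y\Delta_{T_{Y,\iota}}F\Big).
\end{equation}
Under $\E_Y$, let $p_\sigma$ be the probability that $\sigma_Y=\sigma$. Let $Q_\sigma$ be the conditional law of the other variables, $F_\sigma$ the restriction of $F$, and $m_\sigma=Q_\sigma(F_\sigma)$.

We bound the relative entropy of $Q_\sigma$ with respect to $Q_{\sigma'}$ by the chain rule. The marginals of $g$ modulo $\bigoplus\cG_{Y'}$ are images of the measures with Hamiltonians $\cK_\sigma$ and $\cK_{\sigma'}$. The symmetrized relative entropy of these two measures is $\beta$ times the difference of their expectations of $\cK_{\sigma'}-\cK_\sigma$. By Lemma \ref{lem:couple} this is at most $C\beta\cE_Y$. Inside a child, changing $\sigma$ to $\sigma'$ adds $v=(\sigma'-\sigma)h_Y$ to $\zeta$. The conditional relative entropy is
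\[
\beta\Big(\E_{Y'}\big[\cW_{Y'}(\cdot+v)-\cW_{Y'}\big]-\Psi_{Y'}(\zeta+v)+\Psi_{Y'}(\zeta)\Big)\le\beta\|v\|^2_{E_{Y'}} ,
\]
because $\E_{Y'}\partial_v\cW_{Y'}=\partial_v\Psi_{Y'}$, $\Hess\cW_{Y'}\le2$, and $\Psi_{Y'}$ is convex.

The total is at most $C\beta\cE_Y$. By the Bretagnolle--Huber inequality \cite[Lemma 2.6]{Tsy}, the measure $Q_\sigma\wedge Q_{\sigma'}$ has mass at least $\frac12e^{-C\beta\cE_Y}$. Now square the identity
\[
m_\sigma-m_{\sigma'}=(m_\sigma-F_\sigma)+(F_\sigma-F_{\sigma'})+(F_{\sigma'}-m_{\sigma'})
\]
and integrate it against $p_\sigma p_{\sigma'}(Q_\sigma\wedge Q_{\sigma'})\le(p_\sigma Q_\sigma)\wedge(p_{\sigma'}Q_{\sigma'})$. Summing over $\sigma,\sigma'$ gives \eqref{eq:step2}.

\subsubsection*{Step 3: Combining the levels}
Both steps apply to the remainder, taking as its cell all of $E$ and as its children the maximal clusters. Step 2 is needed for it only when it is light. Levels decrease strictly from parent to child. So by \eqref{eq:tau} the constants along any line of descent have product at most $L^{C\beta}$, and
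\[
\Var(F\,|\,\cF)\le L^{C\beta}\,\E\Big[|DF|^2+\sum_{Y,\iota}\Delta_{T_{Y,\iota}}F\ \Big|\ \cF\Big].
\]
Here $Y$ runs over the clusters and the light remainder, so that $\cE_Y\le\log L$.

Fix $\iota$, the set $Y$, its level, and the integers $d(\eta+a)/2\pi$ on $Y$. For the remainder on the torus, fix also the periods of $h_*+a_*$. Then $h_Y$ is a function of the values of $a$ on the edges of $Y$, so $T_{Y,\iota}$ is the restriction of an $8$-shift. The integers have $\ell^1$ norm at most $C\cE_Y$, and the periods are multiples of $2\pi$ of size at most $L$. By Lemma \ref{lem:ent} there are at most $L^{C\log\beta}$ choices in all. Taking expectations and applying Proposition \ref{prop:shift} completes the proof.\qed

\subsection{The force on the remainder}

Convexity also shows that the clusters screen only a small fraction of the field of the remainder. Write $j_e=W'_{a_e}(\eta_e)$.

\begin{lemma}\label{lem:force}
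On a fiber with heavy remainder,
\[
\E\big[\langle j,h_*\rangle\,\big|\,\cF\big]\ge(1-10\eps)\|h_*\|^2-o(1)\cE_*,\qquad\E\big[\|\eta\|^2_{S_*}\,\big|\,\cF\big]\le3\|h_*\|^2+o(1)\cE_* .
\]
\end{lemma}

\begin{proof}
Let $\cK$ be the sum of $\Phi_Y$ over the maximal cells and of $W_{a_e}$ over the remaining edges. Let $\xi$ have density proportional to $e^{-\beta\cK}$ on $h_*+\cG$. On $S_*$, which lies outside the cells, $\xi$ has the law of $\eta$. Replacing $h_*$ by $th_*$ and differentiating the partition function at $t=1$ shows that $\langle j,h_*\rangle$ and $\partial_{h_*}\cK(\xi)$ have the same mean.

Let $\cK^0$ be obtained from $\cK$ by replacing $W_{a_e}(\eta)$ with $\kappa\eta^2/2$ on $S_*$. It is even, and its Hessian is within $3\eps$ of the identity. Let $\xi^0$ have density proportional to $e^{-\beta\cK^0}$ on $\cG$. Since $h_*\perp\cG$, Lemma \ref{lem:couple} and \eqref{eq:W2} give a coupling with
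\[
\|\xi-h_*-\xi^0\|\le6\eps\|h_*\|+C\sqrt{\cE_*}/\beta .
\]
Hence $\partial_{h_*}\cK(\xi)\ge\partial_{h_*}\cK^0(\xi^0)+(1-10\eps)\|h_*\|^2-o(1)\cE_*$. The first term on the right has mean zero by symmetry, which proves the first claim. The second follows from the same coupling, since each $\xi^0_e$ is centered with variance at most $2/\beta$.
\end{proof}

\section{Instability of a heavy remainder}\label{sec:heavy}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:heavy}
We have $\E[F^2;\cE_*>\log L]\le L^{C\beta}\cR_A(F)+\frac14\E F^2$.
\end{proposition}

\subsection{General strategy}

Subtracting a field $h$ from $\eta$ lowers the energy by about $\langle j,h\rangle-\frac12\|h\|^2$. Suppose that $h_*$ is a sum of nearly orthogonal pieces. By Lemma \ref{lem:force}, the gains from removing the pieces separately add up to about $\frac12\|h_*\|^2$, so one of them must be substantial. The difficulty is that each piece must be small and must have integer vorticity.

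\begin{definition}
A \emph{move} $v$ acts on one copy. It consists of a set $S_v\subset\operatorname{supp}a$ and an integer field $m_v$, taken modulo gradients. It sets $a$ to zero on $S_v$, subtracts
\[
h_v=\Pi(2\pi m_v-a\one_{S_v})
\]
from $\eta$, and shifts $\theta$ accordingly. Let $Z_v$ be the set of faces that have $dm_v\ne0$ or an edge in $S_v$. The \emph{size} of $v$ is $\|h_v\|^2+\|dm_v\|_1+\ent(Z_v)$. Moves with disjoint sets $S_v$ are added by adding the $m_v$ and taking the union of the $S_v$.
\end{definition}

Below, $\bE$ denotes expectation over auxiliary randomness.

\begin{lemma}\label{lem:dec}
Suppose that the remainder is heavy, and let $(h,a)$ be either component of $(h_*,a_*)$. There are finitely many independent random moves $v_i$, with deterministic sets $S_{v_i}$ that partition $\operatorname{supp}a$, and deterministic anchors $x_i\in X_*$, such that:
\begin{enumerate}
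\item[(a)] $\sum_i\bE h_{v_i}=h$, and $\sum_{B}\|\sum_{i\in B}\bE h_{v_i}\|^2\le C\|h\|^2$ for every partition of the indices into blocks $B$;
\item[(b)] $\sum_i\bE\|h_{v_i}\|^2\le\|h\|^2+o(1)\cE_*$;
\item[(c)] each $v_i$ has size at most $C\log L$, and $\sum_i\bE\spr(v_i)\le C\beta^{1/4}\cE_*$, where
\[
\spr(v_i)=\|dm_{v_i}\|_1+\sum_{z\in Z_{v_i}}\log(2+|z-x_i|).
\]
\end{enumerate}
Moves for which $Z_{v_i}$ is always empty have no anchor.
\end{lemma}

We prove this lemma next, and deduce the proposition in Section \ref{sec:assemble}.

\subsection{Splitting the field: proof of Lemma \ref{lem:dec}}

Write $X=X_*$ and $\cE=\cE_*$. By Lemma \ref{lem:ent}, $\ent(X)\le C\cE\log\beta$. We cut $h$ along a grid near $X$, and along its own flow lines elsewhere.

\subsubsection*{Step 1: Choosing a grid}
For $\ell=2^k$, cut $\Z/L\Z$ into intervals of length between $\ell$ and $2\ell$, take products, and translate uniformly at random. This divides $\Lambda$ into \emph{tiles}; in the box, tiles are also cut at the boundary. Assign each edge to the tile of its left or lower endpoint. A tile is \emph{occupied} if it is within distance $2$ of $X$. Let $\Sigma$ be the set of faces with edges in two different tiles, at least one of them occupied, and put
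\[
\Theta=\sum_{x\in\Sigma}\sum_{e\in x}(|h_e|+|a_e|).
\]
An edge $e$ appears here with probability at most $C2^{-k}$, and only if $\dist(e,X)\le C2^k$. Also $\sum_e(1+\dist(e,X))^{-2}\le C\ent(X)$. Summing over $k\le\beta^{1/4}$ we get
\[
\sum_k\bE\,\Theta\le C\sum_e\frac{|h_e|+|a_e|}{1+\dist(e,X)}\le C\sqrt{\cE\ent(X)}\le C\cE\sqrt{\log\beta}.
\]
The sum of $1/k$ over $\beta^{1/8}\le k\le\beta^{1/4}$ is of order $\log\beta$. So we can fix a $k$ in this range, and a translation, such that
\begin{equation}\label{eq:grid}
k\,\Theta=o(1)\cE,\qquad N_k(X)\le\ent(X)/k\le\beta^{-1/9}\cE .
\end{equation}
Note that $\ell$ is bounded in terms of $\beta$ alone.

\subsubsection*{Step 2: Occupied tiles}
Let $(u,b)$ be the restriction of $(h,a)$ to an occupied tile, and let $p=\max\{1,\lceil\|u\|^2/\log L\rceil\}$. Split $(u,b)$ into the $p$ pairs $(u/p,b),(u/p,0),\dots,(u/p,0)$. Let $x_0$ be the outer face if the tile touches it, and a face of the tile otherwise.

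For each pair $(u',b')$, put $q=d(u'+b')/2\pi$. Round each $q(x)$, $x\ne x_0$, independently to an adjacent integer $\hat q(x)$ with mean $q(x)$. Define a move by
\[
S_v=\operatorname{supp}b',\qquad m_v=\sum_{x\neq x_0}\hat q(x)\one_{\gamma_x},
\]
where $\gamma_x$ is a shortest dual path from $x$ to $x_0$. Its anchor is a point of $X$ nearest to the tile. The field $2\pi\bE m_v-u'-b'$ has no curl and is supported in a small disc. Hence $\bE h_v=\Pi u'$. Moreover $\|h_v-\Pi u'\|\le C(\ell)$, and by (P2),
\[
\bE\|h_v-\Pi u'\|^2\le Ck\sum_x\Var\hat q(x).
\]
If $p=1$, then $q$ is an integer outside $\Sigma$. Since $\Var\hat q(x)\le|q(x)|$, these errors sum to at most $Ck\Theta$. The tiles with $p\ge2$ produce at most $2\cE/\log L$ moves, whose errors sum to $o(1)\cE$ because $L\ge L_0(\beta)$.

Let $w$ be the restriction of $h$ to the unoccupied tiles. We have shown that the moves of this step contribute at most $\|h\|^2-\|w\|^2+o(1)\cE$ to the sum in (b). Each has size at most $C\log L$, since $\|u'\|^2\le\log L$. Finally,
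\[
\sum_v\bE\|dm_v\|_1\le C\big(\|dh\|_1+\|a\|_1+\Theta\big)\le C\cE ,
\]
so they contribute at most $Ck\cE$ to the sum in (c).

\subsubsection*{Step 3: Flow lines}
The divergence $dw$ is supported on $\Sigma$, and $\|dw\|_1\le\Theta$. By the flow decomposition theorem, $w=\sum_\gamma\phi_\gamma\one_\gamma$ with $0<\phi_\gamma\le2\pi$. Here each $\gamma$ is a dual cycle or a dual path, and it crosses each of its edges in the direction of $w$. We arrange that the outer face occurs only as an endpoint. The other endpoints, called \emph{ends}, lie in $\Sigma$ and have total weight $\|dw\|_1$. Let $r_\gamma$ be the distance between the endpoints of $\gamma$.

For each path $\gamma$, let $\bar\gamma$ be a shortest path with the same endpoints. Take the move with $S_v=\emptyset$ that has $m_v=\one_{\bar\gamma}$ with probability $\phi_\gamma/2\pi$, and $m_v=0$ otherwise. Its anchor is a point of $X$ within distance $C\ell$ of an end. For cycles put $\one_{\bar\gamma}=0$.

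In the box, $\Pi\one_{\bar\gamma}=\Pi\one_\gamma$. On the torus, $z_\gamma=\Pi(\one_\gamma-\one_{\bar\gamma})$ is a constant field of norm at most $2|\gamma|/L$, so
\[
\sum_\gamma\phi_\gamma\|z_\gamma\|\le2\|w\|_1/L\le C\|h\| .
\]
Thus $\sum_\gamma\phi_\gamma z_\gamma$ is the sum of the means of further moves, in each of which $m_v$ is a straight dual cycle or zero, with probabilities summing to at most $C\|h\|$. These moves have $Z_v=\emptyset$, and they contribute $C\|h\|=o(1)\cE$ to (b).

All moves are now defined, and $\sum_i\bE h_{v_i}=\Pi h=h$. Each mean has the form $\Pi u_i+z_i$, with $\sum_i|u_i|\le|h|$ on every edge and $\sum_i\|z_i\|\le C\|h\|$. This proves (a). By (P2) and \eqref{eq:grid}, both (b) and (c) will follow from
\begin{equation}\label{eq:length}
\sum_{\text{ends}}\phi_\gamma\log r_\gamma\le\|w\|^2+o(1)\cE .
\end{equation}

\subsubsection*{Step 4: The lengths of the flow lines}
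It is enough to prove \eqref{eq:length} on a torus. Indeed, in the case of the box we reflect $h$, $a$, $X$, the tiles and the paths to the torus of side $2L$. A path that reaches the boundary joins its mirror image, and $r_\gamma$ does not decrease. The reflected $h$ is still orthogonal to gradients, and has no curl outside the images of $X$.

Let $\sT=\log^2\beta$ and $\ell_b=\ell e^{b\sT}$ for $b\ge0$. Let $\cN_b$ be a maximal $\ell_b$-separated subset of $\cN_{b-1}$, where $\cN_{-1}=X$. Every point of an occupied tile, and every end, is within distance $C\ell_b$ of $\cN_b$. For $b$ with $\ell_{b+3}\le L/4$ and $x\in\cN_b$, let $\phi(x,b)$ be the total weight of the ends in $B(x,C\ell_b)$ with $r_\gamma\ge\ell_{b+2}$. Then
\[
\sum_{\text{ends}}\phi_\gamma\log r_\gamma\le C(k+\sT)\Theta+\sT\sum_{x,b}\phi(x,b).
\]
The first term is $o(1)\cE$. We divide the pairs $(x,b)$ into three classes.

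\emph{Crowded pairs.} These are the pairs for which another point of $\cN_b$ is closer than $\ell_{b+3}$ to $x$. One of the two points is missing from $\cN_{b+3}$. So the number of crowded pairs is at most $C\sum_b(|\cN_b|-|\cN_{b+3}|)\le CN_k(X)$. Each path counted in $\phi(x,b)$ has at least $\ell_b$ edges in $B(x,C'\ell_b)$. Hence the sum of $\phi(x,b)$ over crowded pairs is at most $\langle|w|,\psi\rangle$, where
\[
\psi=\sum_{\text{crowded}}\ell_b^{-1}\one_{B(x,C'\ell_b)} .
\]
For each $b$ these balls have bounded overlap, and $\ell_b$ grows geometrically. So $\|\psi\|^2\le CN_k(X)$. By \eqref{eq:grid}, the crowded pairs contribute at most $C\sT\beta^{-1/18}\cE=o(1)\cE$.

For any other pair, consider the annuli
\[
A=\{2\ell_{b+1}\le|z-x|\le\ell_{b+2}/2\},\qquad A^+=\{C'\ell_b\le|z-x|\le\ell_{b+3}/2\}.
\]
No occupied tile meets $A^+$. There $w=h$, $a=0$ and $dh=0$, so the circulation of $h$ around $A$ is a multiple of $2\pi$. The annuli $A$ are disjoint, and the annuli $A^+$ have bounded overlap. The paths counted in $\phi(x,b)$ cross $A$, so (P3) gives
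\begin{equation}\label{eq:cross}
\sT\phi(x,b)\le(1+o(1))\sqrt{2\pi\sT}\,\|h\|_A .
\end{equation}

\emph{Charged pairs.} If the circulation is not zero, (P3) also gives $\sqrt{2\pi\sT}\le(1+o(1))\|h\|_A$. Then $\sT\phi(x,b)\le(1+o(1))\|w\|_A^2$. These pairs contribute at most $\|w\|^2+o(1)\cE$.

\emph{Neutral pairs.} If the circulation is zero, then $h$ is a gradient on $A^+$. On each side of $A$, the annulus $A^+$ contains of order $\sT$ disjoint dyadic annuli. Use (P4) to cut $h$ off in the one of least energy on each side. The resulting field lies in $\cG$, so it is orthogonal to $h$. This gives $\|h\|_A^2\le C\sT^{-1}\|h\|^2_{A^+}$, and by \eqref{eq:cross}, $\sT\phi(x,b)\le C\|h\|_{A^+}$. The number of pairs is at most $\sum_b|\cN_b|\le C\ent(X)/\sT$. By Cauchy--Schwarz, the neutral pairs contribute at most $C(\cE\ent(X)/\sT)^{1/2}=o(1)\cE$.

This proves \eqref{eq:length} and the lemma.\qed

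\subsection{Proof of Proposition \ref{prop:heavy}}\label{sec:assemble}

A single move of Lemma \ref{lem:dec} may gain too little energy to pay for the choice of its location. We therefore combine nearby moves.

\begin{lemma}\label{lem:gain}
There is an absolute constant $K$ such that, on every fiber with heavy remainder, some move $v$ with $S_v\subset S_*$ and size at most $K\log L$ satisfies
\[
\E[\cW-\cW\circ v\,|\,\cF]\ge c\beta^{-1/4}\log L .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:W1} and \eqref{eq:W2}, any move with $S_v\subset S_*$ satisfies
\begin{equation}\label{eq:gain}
\E[\cW-\cW\circ v\,|\,\cF]\ge\Xi(h_v,S_v)-\big(\tfrac12+3\eps\big)\|h_v\|^2 ,
\end{equation}
where
\[
\Xi(h,S)=\E\Big[\langle j,h\rangle+\sum_{e\in S}(c_0-2\eps\eta_e^2)\ \Big|\ \cF\Big].
\]
The functional $\Xi$ is additive in the move. By Lemma \ref{lem:force},
\begin{equation}\label{eq:Xi}
\Xi(h_*,S_*)\ge(1-16\eps)\|h_*\|^2+c_0|S_*|-o(1)\cE_* .
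\end{equation}

For each copy, list the moves of Lemma \ref{lem:dec} so that their anchors follow the depth-first order of the dyadic tree, with the unanchored moves last. Keep each move independently with a small probability $\lambda$. Go through the list, adding the kept moves to a running sum. Close the current block of indices and start a new sum as soon as the size exceeds $K_1\log L$, and also at the end of each list. Let $n$ be the number of blocks, and $v_B$ the sum in block $B$. By (c), each $v_B$ has size at most $K\log L$, with $K=2K_1+C$.

Write $h_{v_B}$ as $\lambda\sum_{i\in B}\bE h_{v_i}$ plus a sum of centered terms. Whether $i<i'$ lie in the same block is decided before the randomness of $i'$ is revealed. So the cross products of the centered terms have mean zero. Using $\|x+y\|^2\le\frac32\|x\|^2+3\|y\|^2$ together with (a) and (b), we get
\begin{equation}\label{eq:square}
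\bE\sum_B\|h_{v_B}\|^2\le\big(\tfrac32\lambda+C\lambda^2\big)\|h_*\|^2+o(1)\cE_*\le1.7\lambda\|h_*\|^2+o(1)\cE_* ,
\end{equation}
once $\lambda$ is fixed as a small absolute constant. Also $\bE\sum_B\Xi(h_{v_B},S_{v_B})=\lambda\,\Xi(h_*,S_*)$. By \eqref{eq:gain}, \eqref{eq:Xi}, \eqref{eq:square} and \eqref{eq:Estar},
\begin{equation}\label{eq:total}
\bE\sum_B\E[\cW-\cW\circ v_B\,|\,\cF]\ge\lambda\big(0.1\|h_*\|^2+c_0|S_*|\big)-o(1)\cE_*\ge c\,\cE_* .
\end{equation}

It remains to count the blocks. At scales larger than $|z-x_i|$, the dyadic square of a face $z\in Z_{v_i}$ is one of boundedly many near that of $x_i$. Hence
\[
\|dm_{v_B}\|_1+\ent(Z_{v_B})\le C\ent(\{x_i:i\in B\})+C\sum_{i\in B}\spr(v_i).
\]
Because of the depth-first order, $\sum_B\ent(\{x_i:i\in B\})\le2\ent(X_*)+Cn\log L$. All blocks but two have size more than $K_1\log L$. So by \eqref{eq:square}, (c) and Lemma \ref{lem:ent},
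\[
(\bE n-2)K_1\log L\le C\beta^{1/4}\cE_*+C\,\bE n\,\log L ,
\]
with $C$ independent of $K_1$. Taking $K_1=2C$ gives $\bE n\le C'\beta^{1/4}\cE_*/\log L$. By \eqref{eq:total}, some block in some realization has the required gain.
\end{proof}

Let $\cU$ be the event that some move of size at most $K\log L$ lowers $\cW$ by at least $\beta^{-1/2}\log L$. A move is specified by its copy, by $Z_v$, $S_v$ and $dm_v$, and on the torus by two integer periods of size at most $L$. So at most $L^C$ moves occur in the definition of $\cU$, and each is a $4K$-shift.

Let $\cU_v$ be the part of $\cU$ due to the move $v$. On $\cU_v$ we have $F^2\le2\Delta_vF+2F^2\circ v$. For fixed values of $a$ on $S_v$, the move is injective and preserves the reference measure of the other variables. Hence $\E[F^2\circ v;\cU_v]\le(2\pi)^{|S_v|}L^{-\sqrt\beta}\,\E F^2$. With Proposition \ref{prop:shift}, this gives
\begin{equation}\label{eq:U}
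\E[F^2;\cU]\le L^C\cR_A(F)+L^{C-\sqrt\beta}\,\E F^2 .
\end{equation}

Now fix a fiber with heavy remainder, and let $G=\cW-\cW\circ v$ for the move of Lemma \ref{lem:gain}. A crude bound on its variance will do. Given $\sigma$, the field $\eta$ has total variance at most $CL^2$. By Lemma \ref{lem:couple}, its means for different $\sigma$ differ by at most $C(L+\sum_Y\|h_Y\|)\le CL^2\log L$. By \eqref{eq:W1}, $G$ is $C\sqrt{\log L}$-Lipschitz in $\eta$, and changing $a$ outside $S_*$ changes $G$ by at most $\|h_v\|_1$. Hence $\Var(G\,|\,\cF)\le L^6$, and Cantelli's inequality gives
\[
\mathbb P(\cU\,|\,\cF)\ge\mathbb P\big(G\ge\E[G\,|\,\cF]-1\ \big|\ \cF\big)\ge\frac1{1+L^6}.
\]
On such a fiber it follows that
\[
\E[F^2\,|\,\cF]\le L^7\big(\Var(F\,|\,\cF)+\E[F^2\one_\cU\,|\,\cF]\big).
\]
Take expectations, and use Proposition \ref{prop:fiber} and \eqref{eq:U}. For large $\beta$ this proves Proposition \ref{prop:heavy}.\qed

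\section{Spectral gap and mixing time}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\bar f$ be the average of $f$ over global rotations. The Poincar\'e inequality of the circle gives $\mu((f-\bar f)^2)\le L^2\mu(|Df|^2)$, and $\mu(|D\bar f|^2)\le\mu(|Df|^2)$. So we may assume that $f$ is rotation invariant.

Put $F=f(\theta^1)-f(\theta^2)$, where $\theta^1,\theta^2$ are the two copies. Then $\E F^2=2\Var_\mu f$ and $\E|DF|^2=2\mu(|Df|^2)$. The exchange of the copies preserves $\mathbb P$ and changes the sign of $F$. It also preserves each fiber with light remainder, so $\E[F\,|\,\cF]=0$ on these fibers. By Propositions \ref{prop:fiber} and \ref{prop:heavy},
\begin{align*}
\E F^2&\le\E\Var(F\,|\,\cF)+\E[F^2;\cE_*>\log L]\\
&\le L^{C_1\beta}\big(L^{4A\beta}\,\E|DF|^2+L^{-A\beta}\,\E F^2\big)+\tfrac14\E F^2 ,
\end{align*}
where $C_1$ does not depend on $A$. Choose $A=\max\{A_0,C_1+1\}$. The terms with $\E F^2$ on the right can then be absorbed, and $\Var_\mu f\le L^{C\beta}\mu(|Df|^2)$.
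\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mix}]
The heat-bath Dirichlet form is $\mathcal D(f)=\sum_x\mu(\Var_xf)$, where $\Var_x$ is the conditional variance given all spins but $\theta_x$. Let $\tilde f(\theta)=\bE f(\theta+u)$, where the $u_x$ are independent, with a fixed smooth density rescaled to $[-L^{-2},L^{-2}]$. Such translations change the density of $\mu$ by at most a factor $e^{C\beta}$. The one-site conditional densities are bounded above and below in terms of $\beta$. Translating one spin at a time gives $\mu((f-\tilde f)^2)\le C(\beta)L^4\mathcal D(f)$. Differentiating the density of $u_x$ gives $\mu(|D\tilde f|^2)\le C(\beta)L^6\mathcal D(f)$. Theorem \ref{th:main}, applied to $\tilde f$, now bounds the heat-bath relaxation time.

From any initial point, the law of the Langevin dynamics at time $1$ has density at most $e^{C(\beta)L^2}$ with respect to $\mu$, by the Feynman--Kac formula. The same bound holds for the heat-bath dynamics conditioned on every site having been updated, which has probability at least $7/8$ at time $C\log L$. By $L^2$ contraction, in both cases the mixing time is at most $C\log L$ plus $C(\beta)L^2$ times the relaxation time.
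\end{proof}

\end{document}
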